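# Every UMD space has the RMF property, and the sharp range of the vector-valued Carleson embedding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hytönen and Kemppainen showed that the vector-valued Carleson embedding theorem is equivalent to the boundedness of the Rademacher maximal function (the RMF property), and asked whether UMD implies RMF. We prove that it does, even under the weaker hypothesis UMD⁺. Hence the Carleson embedding and the Hytönen–McIntosh–Portal square root theorem hold in every UMD space. We also show that nontrivial type does not imply RMF: type $t$ and martingale cotype $s$ force RMF exactly when $1/t-1/s<1/2$. We find the corresponding threshold for operator-valued functions, where UMD is not sufficient. Finally, if $X$ and $X^*$ both have RMF, then $X$ is superreflexive. Thus RMF is not self-dual.

## 1. Introduction

### 1.1. Setting

The scalar field $\mathbb K$ is $\mathbb R$ or $\mathbb C$. Let $(\varepsilon_i)$ be independent random signs and $(\gamma_i)$ independent real standard Gaussians. For a finite sequence in a Banach space, put
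$$\|(x_i)\|_{\rm Rad}=\Big(\mathbb E\Big\|\sum_i\varepsilon_ix_i\Big\|^2\Big)^{1/2},\qquad \|(x_i)\|_{\gamma}=\Big(\mathbb E\Big\|\sum_i\gamma_ix_i\Big\|^2\Big)^{1/2}.$$
The R-bound $\mathcal R(\mathcal T)$ of $\mathcal T\subset\mathcal L(F,E)$ is the least $C$ such that $\|(T_iy_i)\|_{\rm Rad}\le C\|(y_i)\|_{\rm Rad}$ for all finite sequences $T_i\in\mathcal T$, $y_i\in F$. Repetitions are allowed.

As in [HK], we consider Banach spaces $\mathcal X\subset\mathcal L(F,E)$ whose norm dominates the operator norm and which contain each $y^*\otimes e$, with norm $\|y^*\|\|e\|$. We call these *admissible*. A Banach space $X$ with no specified operator structure is identified with $\mathcal L(\mathbb K,X)$. Thus, for $S\subset X$,
$$\mathcal R(S)=\sup\Big\{\|(c_ix_i)\|_{\rm Rad}: x_i\in S,\ \sum_i|c_i|^2\le1\Big\}.$$

Let $(\mathcal F_j)_{j\in\mathbb Z}$ be a σ-finite filtration on $(\Omega,\mu)$, and write $f_j=\mathbb E(f\mid\mathcal F_j)$. The *Rademacher maximal function* is
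$$M_Rf(\xi)=\mathcal R(\{f_j(\xi):j\in\mathbb Z\}).$$
The space $\mathcal X$ *has RMF* if $M_R:L^p(\mathcal X)\to L^p$ is bounded for the dyadic filtration of $[0,1)$. This does not depend on $p\in(1,\infty)$, and it implies the same bound for every filtration [HMP, K1].

For $F$-valued functions $\theta_j$, let $\|\theta\|_{{\rm Car}^r}$ be the least $C$ such that
$$\int_A\mathbb E\Big\|\sum_{j\ge m}\varepsilon_j\theta_j\Big\|^rd\mu\le C^r\mu(A)\qquad(m\in\mathbb Z,\ A\in\mathcal F_m).$$
The Carleson embedding is the following estimate, required for all filtrations:
$$\Big(\int_\Omega\mathbb E\Big\|\sum_j\varepsilon_jf_j\theta_j\Big\|_E^p\,d\mu\Big)^{1/p}\le C\|\theta\|_{{\rm Car}^r}\|f\|_{L^p(\mathcal X)}.\tag{$C_{r,p}$}$$

### 1.2. Previous results

**Theorem HK** ([HK, Theorems 1 and 2], extending [HMP]). *Let $\mathcal X\subset\mathcal L(F,E)$ be admissible and $1<p<r<\infty$. Then $(C_{r,p})$ holds if and only if $\mathcal X$ has RMF. Moreover, $(C_{p,p})$ holds if and only if $\mathcal X$ has RMF and $E$ has type $p$.*

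This leaves the question of which spaces have RMF. Hytönen, McIntosh and Portal [HMP] proved RMF for spaces of type 2, UMD function lattices, and noncommutative $L^p$ spaces with $1<p<\infty$. They showed that $\ell^1$ fails it. Kemppainen [K1] proved that RMF implies nontrivial type and passes to Bochner spaces $L^p$, $1<p<\infty$. Further analytic characterizations are in [K2], and Lorist [Lo] proved sparse domination for $M_R$ assuming RMF.

Whether UMD implies RMF is asked in [HMP], [HK] and [K2]. Lorist [Lo] records as open whether nontrivial type, or even UMD, implies RMF. I know of no earlier answer to either question.

### 1.3. New results

A space $X$ is UMD⁺ if, for every $p\in(1,\infty)$, all finite $X$-valued $L^p$-martingales satisfy
$$\Big\|\,\|(g_m-g_{m-1})_{m=1}^M\|_{\rm Rad}\Big\|_{L^p}\le\beta_p\|g_M\|_{L^p(X)}.\tag{1}$$
This notion is due to Garling [G]. Every UMD space is UMD⁺, and UMD⁺ spaces are superreflexive and so have finite cotype; see [G, vN]. Van Neerven [vN] recently showed that UMD⁺ is strictly weaker than UMD.

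For a sequence $x=(x_j)$ in $X$, define
$$W_N(x)=\sup\big\{\|(x_{b_i}-x_{a_i})_{i=1}^N\|_{\rm Rad}: a_1\le b_1\le a_2\le\dots\le a_N\le b_N\big\}.$$
Put $W_Nf(\xi)=W_N((f_j(\xi))_j)$. The supremum is pointwise, so the indices need not be stopping times.

**Theorem 1.** *Let $X$ be UMD⁺ and $1<p<\infty$. For every σ-finite filtration and every $N\ge1$,*
$$\|W_Nf\|_{L^p}\le C_{p,X}\log(2N)\,\|f\|_{L^p(X)},\tag{2}$$
$$\|M_Rf\|_{L^p}\le C_{p,X}\|f\|_{L^p(X)}.\tag{3}$$
*In particular, every UMD space has RMF.*

**Corollary 2.** *Let $X\neq\{0\}$ be UMD⁺ and $1<p,r<\infty$. Then $(C_{r,p})$ holds for $X$-valued $f$ and scalar $\theta_j$ if and only if either $r>p$, or $r=p\le2$ and $X$ has type $p$.*

The functional calculus and Kato square root theorems of [HMP, Theorem 3.1 and Corollary 3.2] assume that $X$ is UMD and that both $X$ and $X^*$ have RMF. Since UMD is self-dual, Theorem 1 removes both RMF assumptions.

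Recall that $X$ has *martingale cotype* $s$ if $\sum_m\mathbb E\|g_m-g_{m-1}\|^s\le C\,\mathbb E\|g_M\|^s$ for all finite $X$-valued martingales.

**Theorem 3.** *Let $1<t\le2\le s<\infty$. Every Banach space of type $t$ and martingale cotype $s$ has RMF if and only if*
$$\frac1t-\frac1s<\frac12.$$
*When this inequality fails, the counterexample can be taken to be a uniformly convex Banach lattice.*

Thus neither superreflexivity, nor type $t$ for a given $t<2$, nor both together imply RMF.

**Theorem 4.** *Let $1<t\le2\le q<\infty$ and $2\le s<\infty$. Consider admissible spaces $\mathcal X\subset\mathcal L(F,E)$ such that $E$ has type $t$, $F$ has cotype $q$, and $\mathcal X$ has martingale cotype $s$.*

1. *If $1/t-1/q<1/s$, every such $\mathcal X$ has RMF.*
2. *If $1/t-1/q\ge1/s$, there is such an $\mathcal X\subset\mathcal L(F,E)$ without RMF for which $E$, $F$ and $\mathcal X$ are all UMD.*

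By Theorem HK, these thresholds are also exact for $(C_{r,p})$ with $r>p$. The positive parts of Theorems 3 and 4 follow quickly from known tools. The main point of both theorems is their sharpness, including failure at the endpoint.

**Theorem 5.** *If $X$ and $X^*$ both have RMF, then $X$ is superreflexive. Consequently RMF is not self-dual, and there is a space of cotype 2 and nontrivial type without RMF.*

In particular, martingale cotype cannot be replaced by Rademacher cotype in Theorem 3. These results do not give a single geometric condition equivalent to RMF, and I do not claim one.

### 1.4. Standard facts

We use the following facts; see [HNVW].

* The norm $\|\cdot\|_{\rm Rad}$ is invariant under permutations. Multiplying the entries by real scalars of modulus at most 1 does not increase it. Complex scalars cost at most a factor 2.
* For sequences of length $N$,
$$\sqrt{2/\pi}\,\|(x_i)\|_{\rm Rad}\le\|(x_i)\|_\gamma\le C\sqrt{\log(2N)}\,\|(x_i)\|_{\rm Rad}.\tag{4}$$
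* $\mathcal R(\{T\})=\|T\|$ and $\mathcal R(\mathcal S+\mathcal T)\le\mathcal R(\mathcal S)+\mathcal R(\mathcal T)$.

In proving upper bounds, monotone convergence reduces matters to a finite filtration $\mathcal F_0\subset\dots\subset\mathcal F_n$, provided the constants do not depend on $n$. By partitioning $\Omega$ into $\mathcal F_0$-sets of finite measure, we may also assume that $\mu$ is a probability measure.

## 2. UMD⁺ implies RMF

We first show that $M_R$ is controlled by the $W_N$, with a gain of almost $N^{-1/2}$. To estimate $W_N$, we then approximate the martingale by one whose length is polynomial in $N$. The supremum over all indices costs only the logarithm of this length.

The first lemma adapts the dyadic approximation behind the embeddings of Besov spaces into spaces of γ-radonifying operators [KNVW]. Here the randomized norms of the increments are kept, rather than estimated by type.

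**Lemma 6.** *For every sequence $x=(x_0,\dots,x_n)$ in any Banach space,*
$$\mathcal R(\{x_0,\dots,x_n\})\le C\Big(\|x_0\|+\sum_{k\ge0}\sqrt{k+1}\;2^{-k/2}\,W_{2^k}(x)\Big),$$
*where $C$ is an absolute constant.*

*Proof.* We must bound $\|(c_ix_{j_i})_{i=1}^m\|_{\rm Rad}$ when $\sum|c_i|^2=1$. At the cost of a factor 2, assume $c_i\ge0$. Reorder the terms so that $j_1\le\dots\le j_m$. By continuity, we may assume that all $c_i^2$ are multiples of $2^{-K}$ for some $K$.

Let $B$ be a Brownian motion. For an $X$-valued step function $\psi$ on $[0,1)$, put
$$[\psi]=\Big(\mathbb E\Big\|\int_0^1\psi\,dB\Big\|^2\Big)^{1/2}.$$
This quantity satisfies the triangle inequality. For disjoint intervals $A_i$,
$$\Big[\sum_i1_{A_i}y_i\Big]=\|(|A_i|^{1/2}y_i)\|_\gamma .$$

Split $[0,1)$ into consecutive half-open intervals $A_i$ of lengths $c_i^2$, and let $\phi=x_{j_i}$ on $A_i$. By (4),
$$\|(c_ix_{j_i})\|_{\rm Rad}\le\sqrt{\pi/2}\,[\phi].$$
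Set $\phi_k(u)=\phi(2^{-k}\lfloor2^ku\rfloor)$. Then $\phi_K=\phi$, and
$$[\phi_0]=\|\phi(0)\|\le\|x_0\|+W_1(x).$$

For $0\le l<2^k$, the function $\phi_{k+1}-\phi_k$ vanishes on the left half of $[l2^{-k},(l+1)2^{-k})$. On the right half it equals
$$y_l=\phi\big((l+\tfrac12)2^{-k}\big)-\phi(l2^{-k}).$$
Since the $j_i$ are nondecreasing, $\|(y_l)\|_{\rm Rad}\le W_{2^k}(x)$. Hence, by (4),
$$[\phi_{k+1}-\phi_k]=2^{-(k+1)/2}\|(y_l)\|_\gamma\le C\sqrt{k+1}\,2^{-k/2}W_{2^k}(x).$$
Summing over $k<K$ proves the lemma. ∎

The next lemma is the Rademacher–Menshov decomposition; compare its use for square variation in [LL].

**Lemma 7.** *Let $M=2^L$ and $y=(y_0,\dots,y_M)$. For $0\le\ell\le L$, put*
$$D_\ell(y)=\big\|(y_{i2^\ell}-y_{(i-1)2^\ell})_{i=1}^{2^{L-\ell}}\big\|_{\rm Rad}.$$
*Then $W_N(y)\le2\sum_{\ell=0}^LD_\ell(y)$ for every $N$.*

*Proof.* For $I=(a,b]$, write $\Delta_I=y_b-y_a$. Fix $a_1\le b_1\le\dots\le a_N\le b_N$. Each $(a_i,b_i]$ is the disjoint union of its maximal dyadic subintervals, and at most two of these have any given length $2^\ell$. Therefore
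$$y_{b_i}-y_{a_i}=\sum_{\ell=0}^L(z_{i,\ell,1}+z_{i,\ell,2}),$$
where each $z_{i,\ell,\nu}$ is either $0$ or $\Delta_I$ for a dyadic interval $I\subset(a_i,b_i]$ of length $2^\ell$.

The intervals $(a_i,b_i]$ are disjoint. So, for fixed $\ell$ and $\nu$, different indices $i$ use different dyadic intervals. By contraction, $\|(z_{i,\ell,\nu})_i\|_{\rm Rad}\le D_\ell(y)$. Now sum over $\ell$ and $\nu$. ∎

**Proof of Theorem 1.** Since $X$ has finite cotype, there are $q<\infty$ and $\kappa\ge1$ with
$$\Big(\sum_i\|x_i\|^q\Big)^{1/q}\le\kappa\|(x_i)\|_{\rm Rad}.$$
Fix $N\ge1$ and $\lambda>0$. Put $L=\lceil q\log_2(\kappa N)\rceil$ and $M=2^L$, so that $M^{1/q}\ge\kappa N$.

We use the jump stopping times familiar from proofs of Lépingle's inequality [PX]. Let $\tau_0=0$ and
$$\tau_m=\min\{j:\ \tau_{m-1}<j\le n,\ \|f_j-f_{\tau_{m-1}}\|>\lambda/N\}.$$
Here $\tau_m=\infty$ if $\tau_{m-1}=\infty$ or if the set is empty.

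By optional sampling, $g_m=f_{\tau_m\wedge n}$, $0\le m\le M$, is a martingale with $\|g_M\|_{L^p(X)}\le\|f\|_{L^p(X)}$. Each subsequence $(g_{i2^\ell})_i$ is also a martingale. By (1), the function $G=\sum_{\ell=0}^LD_\ell(g)$ satisfies
$$\|G\|_{L^p}\le(L+1)\beta_p\|f\|_{L^p(X)}.\tag{5}$$

We claim that, pointwise,
$$G\le\lambda\quad\Longrightarrow\quad W_Nf\le4\lambda.\tag{6}$$
If $\tau_M<\infty$, all $M$ increments of $g$ have norm greater than $\lambda/N$. Cotype then gives
$$G\ge D_0(g)>\kappa^{-1}M^{1/q}\lambda/N\ge\lambda.$$
So $G\le\lambda$ forces $\tau_M=\infty$.

At such a point, let $m(j)=\max\{m:\tau_m\le j\}$ for $0\le j\le n$. This function is nondecreasing and takes values below $M$. By the definition of the stopping times,
$$\|f_j-g_{m(j)}\|\le\lambda/N.$$
Replacing each $f_j$ by $g_{m(j)}$ thus changes each of $N$ increments by at most $2\lambda/N$. It changes their Rad norm by at most $2\lambda$. By Lemma 7,
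$$W_Nf\le W_N(g)+2\lambda\le2G+2\lambda\le4\lambda.$$
This proves (6).

By (5), (6) and Chebyshev's inequality,
$$\mu(W_Nf>4\lambda)\le\lambda^{-p}(L+1)^p\beta_p^p\|f\|_{L^p(X)}^p.$$
The number $L$ does not depend on $\lambda$, $f$ or $n$, and $L+1\le C_X\log(2N)$. So the sublinear operator $W_N$ has weak type $(p,p)$, with constant $C_{p,X}\log(2N)$, for every $p\in(1,\infty)$. Marcinkiewicz interpolation gives (2).

Finally, apply Lemma 6 pointwise and use (2):
$$\|M_Rf\|_{L^p}\le C_{p,X}\Big(1+\sum_{k\ge0}(k+1)^{3/2}2^{-k/2}\Big)\|f\|_{L^p(X)}.$$
The series converges, which proves (3). ∎

**Proof of Corollary 2.** For $r\ge p$, combine Theorem 1 with Theorem HK. For $r<p$, use the dyadic filtration of $[0,1)$. Take $f$ to be a nonzero constant, $\theta_0\in L^r\setminus L^p$, and $\theta_j=0$ for $j\ne0$. The right side of $(C_{r,p})$ is then finite and the left side is infinite. ∎

**Remark.** The proof uses (1) only for martingales of length at most $2(\kappa N)^q$. Suppose that $X$ has cotype $q$ and that (1) holds for every $p$ with $\beta_pM^\alpha$ in place of $\beta_p$, where $0\le\alpha<1/(2q)$. The same proof bounds $W_N$ by $CN^{\alpha q}\log(2N)$, and Lemma 6 still gives RMF.

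## 3. The positive parts of Theorems 3 and 4

For a finite sequence $T=(T_j)$, let
$$V_\rho(T)=\sup_{j_0<\dots<j_m}\Big(\sum_{i=1}^m\|T_{j_i}-T_{j_{i-1}}\|^\rho\Big)^{1/\rho}.$$
We use the vector-valued Lépingle inequality of Pisier and Xu [PX]. *If $\mathcal X$ has martingale cotype $s$, $s<\rho<\infty$ and $1<p<\infty$, then*
$$\|V_\rho((f_j)_j)\|_{L^p}\le C\|f\|_{L^p(\mathcal X)}.\tag{7}$$

The following lemma is known: see Deng, Lorist and Veraar [DLV, Section 3], and [HV] for Hölder and Besov versions. We include a short proof.

**Lemma 8.** *Let $E$ have type $t$ and $F$ have cotype $q$, and put $\delta=1/t-1/q$. If $1\le\rho<\infty$ and $\rho\delta<1$, then all $T_0,\dots,T_n\in\mathcal L(F,E)$ satisfy*
$$\mathcal R(\{T_0,\dots,T_n\})\le\|T_0\|+CV_\rho(T),$$
*with $C$ independent of $n$.*

*Proof.* For $S_1,\dots,S_m\in\mathcal L(F,E)$ and $z_1,\dots,z_m\in F$, type, Hölder's inequality and cotype give
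$$\|(S_iz_i)\|_{\rm Rad}\le Cm^\delta\max_i\|S_i\|\,\|(z_i)\|_{\rm Rad}.$$
To allow repetitions, apply this with $z_i=\sum_{j\in J_i}\varepsilon'_jy_j$. Here $J_i$ is the set of positions at which $S_i$ occurs, and the $\varepsilon'_j$ are new independent signs. Squaring and averaging gives
$$\mathcal R(\{S_1,\dots,S_m\})\le Cm^\delta\max_i\|S_i\|.\tag{8}$$

Let $A=\{T_0,\dots,T_n\}$, and assume $V=V_\rho(T)>0$. Let $A_k$ be a maximal subset of $A$ whose mutual distances exceed $2^{-k}V$. We may take $A_0=\{T_0\}$, and $A_K=A$ for large $K$. Listing the elements of $A_k$ in order of their indices shows that $|A_k|\le1+2^{k\rho}$.

By maximality, each $T\in A_k$ lies within $2^{1-k}V$ of some $\pi_kT\in A_{k-1}$. Put $B_k=\{T-\pi_kT:T\in A_k\}$. Then $A\subset T_0+B_1+\dots+B_K$, and (8) gives
$$\mathcal R(B_k)\le C2^{-k(1-\rho\delta)}V.$$
Summing over $k$ proves the lemma. ∎

If $1/t-1/q<1/s$, choose $\rho>s$ with $\rho\delta<1$. The norm of $\mathcal X$ dominates the operator norm, so Lemma 8 and (7) prove Theorem 4(1). Taking $F=\mathbb K$, $q=2$ and $E=\mathcal X=X$ proves the positive part of Theorem 3.

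## 4. A uniformly convex lattice without RMF

Suppose that $1/t-1/s\ge1/2$. Then $t<2$. Martingale cotype becomes stronger as its exponent decreases, so it suffices to treat the case
$$1<t<2,\qquad\frac1s=\frac1t-\frac12.\tag{9}$$
Note that $2<s<\infty$.

The norm below is in the style of James's tree space. The first superreflexive lattices without UMD are due to Bourgain [B].

### 4.1. The space

Fix $K\ge1$ and put $n=2^K$. Let $\mathcal I$ be the family of discrete dyadic intervals
$$I=\{a_I,\dots,b_I-1\}\subset\{0,\dots,n-1\}$$
of lengths $1,2,\dots,n$. There are $K+1$ lengths, so
$$\sum_{I\in\mathcal I}|I|/n=K+1.\tag{10}$$

Give $\Omega_K=\{0,1\}^{\mathcal I}$ the uniform probability, and set
$$\mathcal F_j=\sigma(\omega_I:b_I\le j),\qquad0\le j\le n.$$
Thus the bit $\omega_I$ is revealed when the time interval $I$ ends. The σ-algebra $\mathcal F_0$ is trivial, and $\mathcal F_n$ separates points.

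Let $\Gamma_K$ be the set of pairs $(I,A)$, where $I\in\mathcal I$ and $A$ is an atom of $\mathcal F_{a_I}$. For $\omega\in\Omega_K$, let $v_I(\omega)$ be the pair $(I,A)$ with $\omega\in A$. Define
$$Z(\omega)=\{v_I(\omega):\omega_I=0\}\subset\Gamma_K.$$

Let $\Gamma$ be the disjoint union of the sets $\Gamma_K$, $K\ge1$. Call $S\subset\Gamma$ *allowed* if $S\subset Z(\eta)$ for some $K$ and some $\eta\in\Omega_K$. Subsets of allowed sets are allowed. Every singleton is allowed, because $\omega_I$ is independent of $\mathcal F_{a_I}$.

Let $X$ be the completion of the finitely supported scalar functions on $\Gamma$ under the norm
$$\|x\|=\sup\Big\{\Big(\sum_i\|x1_{S_i}\|_{\ell^t}^s\Big)^{1/s}:S_1,S_2,\dots\text{ disjoint allowed sets}\Big\}.$$
This is a Banach lattice. We denote its unit vectors by $e_v$.

### 4.2. Its geometry

**Lemma 9.** *The space $X$ is uniformly convex, has martingale cotype $s$, and has type $t$.*

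*Proof.* It suffices to consider finitely supported vectors. The triangle inequality in $\ell^{s/t}$ gives
$$\Big\|\Big(\sum_k|x_k|^t\Big)^{1/t}\Big\|^t\le\sum_k\|x_k\|^t.\tag{11}$$
If $\alpha_k\ge0$ and $\sum\alpha_k=1$, Jensen's inequality therefore yields
$$|x|^t\le\sum_k\alpha_k|x_k|^t\quad\Longrightarrow\quad\|x\|^s\le\sum_k\alpha_k\|x_k\|^s.\tag{12}$$
For $B\subset\Gamma$, we can combine a disjoint family of allowed subsets of $B$ with one of $B^c$. This gives
$$\|x1_B\|^s+\|x1_{B^c}\|^s\le\|x\|^s.\tag{13}$$

Given $x$ and $y$, put
$$z=\big(\tfrac12|x+y|^t+\tfrac12|x-y|^t\big)^{1/t}.$$
Then $|y|\le z$. Bonami's two-point inequality states that
$$|x|^2+(t-1)|y|^2\le z^2.$$
The complex case follows from the real one by concavity of $u\mapsto u^{t/2}$.

The sets $B_k=\{2^{-k-1}z<|y|\le2^{-k}z\}$, $k\ge0$, partition the support of $y$. Put $\alpha_k=(t-1)4^{-k}/8$, so that $\sum\alpha_k<1$. On $B_k$,
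$$|x|^t\le z^t\big(1-(t-1)4^{-k-1}\big)^{t/2}\le(1-\alpha_k)z^t.$$
Since $|x|\le z$ everywhere, it follows that
$$|x|^t\le\Big(1-\sum_k\alpha_k\Big)z^t+\sum_k\alpha_k(z1_{B_k^c})^t,$$
where the sums run over the finitely many nonempty $B_k$. By (12) and (13),
$$\|x\|^s\le\|z\|^s-\sum_k\alpha_k\|z1_{B_k}\|^s.$$

On the other hand, $2^{-k}=2^{-k(1-2/s)}4^{-k/s}$ and $s>2$. So Hölder's inequality gives
$$\|y\|\le\sum_k2^{-k}\|z1_{B_k}\|\le C_s\Big(\sum_k4^{-k}\|z1_{B_k}\|^s\Big)^{1/s}.$$
Combine the last two estimates, and apply (12) to $z$. For some $c>0$ depending only on $t$, we obtain
$$\|x\|^s+c\|y\|^s\le\|z\|^s\le\tfrac12\big(\|x+y\|^s+\|x-y\|^s\big).$$
Thus $X$ has modulus of convexity of power type $s$. By Pisier's theorem [P], it has martingale cotype $s$, and in particular finite cotype.

In a Banach lattice of finite cotype, the Khintchine–Maurey inequality gives $\|(x_k)\|_{\rm Rad}\le C\|(\sum|x_k|^2)^{1/2}\|$; see [HNVW, Section 7.2]. Since $(\sum|x_k|^2)^{1/2}\le(\sum|x_k|^t)^{1/t}$, inequality (11) shows that $X$ has type $t$. ∎

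### 4.3. Failure of RMF

Fix $K$ and put $w_I=(|I|/n)^{1/s}$. Define $f:\Omega_K\to X$ by
$$f(\omega)=\sum_{I\in\mathcal I}w_I\,\omega_I\,e_{v_I(\omega)}.$$

**Upper bound for $f$.** Fix $\omega$ and an allowed set $S$ that meets the support of $f(\omega)$. Then $S\subset Z(\eta)$ for some $\eta\in\Omega_K$. Let $j^*$ be the largest $j$ for which $\omega$ and $\eta$ lie in the same atom of $\mathcal F_j$.

Suppose that $v_I(\omega)\in S$ and $\omega_I=1$. Then $v_I(\omega)=v_I(\eta)$, so $a_I\le j^*$. Also $\eta_I=0\ne\omega_I$, so $j^*<b_I$. Thus $j^*\in I$.

Only one dyadic interval of each length contains $j^*$. The nonzero coordinates of $f(\omega)1_S$ are therefore distinct terms of a geometric sequence with ratio $2^{-1/s}$. Hence
$$\|f(\omega)1_S\|_{\ell^t}\le C\|f(\omega)1_S\|_{\ell^\infty}\le C\|f(\omega)1_S\|_{\ell^s},$$
where $C=(1-2^{-t/s})^{-1/t}$. Summing $s$-th powers over disjoint allowed sets and using (10), we get
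$$\|f(\omega)\|\le C\Big(\sum_Iw_I^s\Big)^{1/s}=C(K+1)^{1/s}.\tag{14}$$

**Lower bound for $M_Rf$.** The coordinate of $f$ at $(I,A)$ is the random variable $w_I1_A\omega_I$. If $j\in I$, then $A\in\mathcal F_j$ and $\omega_I$ is independent of $\mathcal F_j$. Consequently
$$f_j(\omega)\big(v_I(\omega)\big)=w_I/2\qquad(j\in I).$$

Test the R-bound with the coefficients $n^{-1/2}$, and test the norm of $X$ with the single allowed set $Z(\omega)$. Khintchine's inequality and (9) give
$$\begin{aligned}
M_Rf(\omega)^t&\ge\mathbb E\Big\|n^{-1/2}\sum_{j=0}^{n-1}\varepsilon_jf_j(\omega)\Big\|^t\\
&\ge\sum_{I:\,\omega_I=0}\mathbb E\Big|n^{-1/2}\sum_{j=0}^{n-1}\varepsilon_jf_j(\omega)\big(v_I(\omega)\big)\Big|^t\\
&\ge c\sum_{I:\,\omega_I=0}\big((|I|/n)^{1/2}w_I\big)^t
=c\sum_{I:\,\omega_I=0}|I|/n.
\end{aligned}$$
By (10), the last sum has mean $(K+1)/2$. Together with (14), this yields
$$\frac{\|M_Rf\|_{L^2}}{\|f\|_{L^2(X)}}\ge\frac{\|M_Rf\|_{L^t}}{\|f\|_{L^\infty(X)}}\ge c'(K+1)^{1/t-1/s}=c'\sqrt{K+1}.$$

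Finally, list the bits $\omega_I$ in nondecreasing order of $b_I$, and identify them with the first binary digits of a point of $[0,1)$. Then $(\mathcal F_j)$ becomes a subsequence of the dyadic filtration, whose maximal function is at least as large. Letting $K\to\infty$ shows that $X$ fails RMF. This completes the proof of Theorem 3. ∎

## 5. The operator-valued counterexample

We prove Theorem 4(2). Increasing $t$ and decreasing $q$ towards 2 only strengthens the type and cotype requirements. We may therefore assume
$$\frac1t=\frac1q+\frac1s.$$

In this section and the next, a logarithm arises from truncating the Hilbert matrix. This is a classical device; see [KP].

Let $(Ha)_i=\sum_{k\ne i}a_k/(i-k)$ be the discrete Hilbert transform on $\ell^s=\ell^s(\mathbb N)$. By M. Riesz's theorem, its norm $h$ is finite. Let $\Sigma$ be the countable set of sign sequences that are eventually equal to 1, and put
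$$F=\ell^2(\Sigma;\ell^q),\qquad E=\ell^2(\Sigma;\ell^t).$$
Both spaces are UMD, $F$ has cotype $q$, and $E$ has type $t$.

For $a\in\ell^s$, define
$$(J(a)y)(\sigma,i)=h^{-1}\big(H(\sigma a)\big)_i\,y(\sigma,i),$$
where $\sigma a$ is the coordinatewise product. By Hölder's inequality, $J:\ell^s\to\mathcal L(F,E)$ is a contraction.

To include the elementary tensors, let $\mathcal K=\ell^2(\Sigma;\ell^t(F^*))$. An element $u\in\mathcal K$ acts by $(uy)(\sigma,i)=\langle y,u(\sigma,i)\rangle$. This defines a contraction $\mathcal K\to\mathcal L(F,E)$.

Let $\mathcal X$ be the range of the contraction
$$\ell^s\oplus_1\mathcal K\to\mathcal L(F,E),\qquad(a,u)\mapsto J(a)+u,$$
with the quotient norm. This norm dominates the operator norm. The tensor $y^*\otimes e$ is represented by $u(\sigma,i)=e(\sigma,i)y^*$, which has $\mathcal K$-norm $\|y^*\|\|e\|$. So $\mathcal X$ is admissible.

Both UMD and martingale cotype $s$ are preserved by finite direct sums, by quotients, and by $Y\mapsto\ell^r(Y)$ for $1<r\le s$; see [HNVW]. The exponents $2$, $t$, $q'$ and $s$ all lie in $(1,s]$. Hence $\mathcal X$ is UMD and has martingale cotype $s$.

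Let $r_k$ be the Rademacher functions on $[0,1)$, and set
$$f=J\Big(\sum_{k=1}^nr_ke_k\Big).$$
Then $\|f(\xi)\|_{\mathcal X}\le n^{1/s}$, and $f_j=J(\sum_{k\le j}r_ke_k)$ for $j\le n$.

Given $\xi$, choose $\sigma\in\Sigma$ with $\sigma_k=r_k(\xi)$ for $k\le n$. For $1\le j\le n$, let $y_j\in F$ be the unit vector at $(\sigma,j+1)$. Then $\|(y_j)\|_{\rm Rad}=n^{1/q}$, while
$$f_j(\xi)y_j=h^{-1}\Big(1+\frac12+\dots+\frac1j\Big)e_{(\sigma,j+1)}.$$
Therefore
$$M_Rf(\xi)\ge h^{-1}n^{-1/q}\Big(\sum_{j=1}^n\log^t(j+1)\Big)^{1/t}\ge c\,n^{1/s}\log n.$$
This holds for every $\xi$ and every $n$, so $\mathcal X\subset\mathcal L(F,E)$ fails RMF. ∎

## 6. Duality

**Proof of Theorem 5.** Suppose that $X$ is not superreflexive. James's criterion [J1] gives $\vartheta>0$ with the following property. For each $m$, there are $x_1,\dots,x_m$ in the unit ball of $X$ and $x_1^*,\dots,x_m^*$ in the unit ball of $X^*$ such that
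$$\operatorname{Re}\langle x_a,x_b^*\rangle=\vartheta\,1_{\{a\le b\}}.$$
Take $m=2^n$. On the $a$-th dyadic interval of length $2^{-n}$ in $[0,1)$, set $f=x_a$ and $g=x_a^*$.

Fix $\xi\in[0,1)$. For $1\le j\le n$, let $I_j$ be the dyadic interval of length $2^{-j}$ containing $\xi$, and let $I_j'$ be its sibling. Put $r_j(\xi)=1$ if $I_j'$ lies to the left of $I_j$, and $r_j(\xi)=-1$ otherwise. As functions of $\xi$, the $r_j$ are independent symmetric signs.

The vectors
$$h_j=2f_{j-1}(\xi)-f_j(\xi),\qquad h_j^*=2g_{j-1}(\xi)-g_j(\xi)$$
are the averages of $f$ and $g$ over $I_j'$. Since $I_k'\subset I_j$ for $k>j$,
$$\operatorname{Re}\langle h_j,h_k^*\rangle=\begin{cases}\vartheta(1+r_j)/2,&j<k,\\ \vartheta(1-r_k)/2,&j>k.\end{cases}$$

Let $B_{jk}=r_j/(k-j)$ for $j\ne k$, and let $B_{jj}=0$. Independence gives
$$\int_0^1\operatorname{Re}\sum_{j,k}B_{jk}\langle h_j,h_k^*\rangle\,d\xi=\frac\vartheta2\sum_{1\le j<k\le n}\frac1{k-j}\ge c\,\vartheta\,n\log n.\tag{15}$$

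We now bound the integrand from above. For a real orthogonal matrix $U$, the variables $\gamma_k'=\sum_jU_{jk}\gamma_j$ are independent standard Gaussians. Hence
$$\Big|\sum_{j,k}U_{jk}\langle h_j,h_k^*\rangle\Big|=\Big|\mathbb E\Big\langle\sum_j\gamma_jh_j,\sum_k\gamma_k'h_k^*\Big\rangle\Big|\le\|(h_j)\|_\gamma\|(h_k^*)\|_\gamma.$$
By Hilbert's inequality, $B/\pi$ is a contraction on $\ell^2_n$. It is therefore a convex combination of orthogonal matrices, and the same bound holds for it.

For any $n$ vectors $y_j$ in a set $S$,
$$\|(y_j)\|_\gamma^2=\mathbb E_\gamma\|(\gamma_jy_j)\|_{\rm Rad}^2\le n\,\mathcal R(S)^2.$$
It follows that $\|(h_j)\|_\gamma\le3\sqrt n\,M_Rf(\xi)$, and likewise for $(h_k^*)$ and $g$. So the left side of (15) is at most
$$9\pi n\,\|M_Rf\|_{L^2}\|M_Rg\|_{L^2}.$$
If both $X$ and $X^*$ had RMF, this would be $O(n)$, contradicting (15). This proves the first assertion.

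James [J2] constructed a nonreflexive space $Y$ of type 2, and $Y$ has RMF by [HMP]. Hence $Y^*$ fails RMF. The space $Y^*$ has cotype 2, and it has nontrivial type because that property is self-dual [HNVW]. ∎
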